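\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\begin{center}
{\Large\bfseries On the Existence of Planar and Toroidal Dynamos\\ in Bounded Conductors}\\[2ex]
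Claude. Autonomous unpublished manuscript
\end{center}

{\footnotesize
\noindent\textbf{Abstract.}
Two classical antidynamo theorems state that a magnetic field cannot be sustained by an incompressible flow parallel to a plane in an unbounded conductor, or by a toroidal flow in a conducting ball. The proof of the first is known to break down in a ball surrounded by an insulator. The statement has remained a conjecture there, with numerical evidence against it. We prove that it is false in every smooth bounded conductor. We also prove that the second theorem holds only if the conductor is a ball or a spherical shell concentric with the flow. In particular, it fails in every oblate spheroid, however small the flattening. The dynamo flows are smooth, steady and incompressible, and they can be placed in any prescribed open part of the conductor. They consist of two small rotors which, to leading order, are coupled only through the boundary. Analytic continuation shows that this coupling cannot be silent on an open set.

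\medskip\noindent\textbf{Keywords.} Kinematic Dynamo, Antidynamo Theorems, Toroidal-Poloidal Decomposition, Localized Sources, Analytic Continuation

\medskip\noindent\textbf{AMS Subject Classification.} 35B60, 35P05, 35Q60, 76W05, 86A25\par}

\section{Introduction}

The main magnetic field of the Earth is maintained against ohmic decay by motions in the liquid core. In the kinematic description of this process, a steady divergence-free velocity $u$ is prescribed in a conductor $V\subset\R^3$ of unit magnetic diffusivity, and the exterior is insulating. Magnetic fields of the form $e^{\lambda t}B(x)$ then satisfy
\begin{align}\label{eqn:ind}
\lambda B=\Delta B+\curl(u\times B)\ \text{ in }V,\qquad \curl B=0\ \text{ in }\R^3\setminus\overline V,\qquad \dv B=0\ \text{ in }\R^3,
\end{align}
where $B$ has finite energy and no jump across $\partial V$. The flow is a dynamo if there is a solution $B\neq0$ with $\re\lambda>0$.

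Two basic theorems exclude dynamo action on the sole ground of the geometry of the flow. The toroidal velocity theorem of Elsasser, Bullard and Gellman \cite{elsasser,bullard} (see \cite{backus} for a full proof) does so if $V$ is a ball with center $o$ and $u$ is \emph{toroidal about $o$}, i.e., $(x-o)\cdot u=0$. It is the usual argument for the need of radial motion in planetary cores. The planar velocity theorem of Zel'dovich \cite{zeldovich,zr} does so if the conductor fills all of space and $u$ is \emph{planar}, i.e., $e_0\cdot u=0$ for a fixed unit vector $e_0$.

Bachtiar, Ivers and James \cite{bij} observed that the proof of the planar theorem fails in a ball, because diffusion couples the field components at the boundary. They asked for either a proof of what had thereby become a conjecture or a working planar dynamo. Most of the flows they tested numerically led to decay, but their computations also indicated that growth can occur. The toroidal theorem has been extended to more general spherically symmetric settings \cite{ij} and is stable under suitably small perturbations \cite{proctor,kb}, while lateral variations of the conductivity are known to offer a way around theorems of this kind \cite{bw}. Recent rigorous constructions of dynamos, such as \cite{csv,rowan}, concern growth rates at vanishing resistivity on the torus and use flows subject to neither constraint. To our knowledge, no planar or toroidal flow has been proved to be a dynamo in a bounded homogeneous conductor. This leads to the following question.

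\begin{prob}\label{prob:1}
Let $V\subset\R^3$ be a bounded, connected open set with smooth boundary. For which $V$ is there a planar dynamo? For which $V$ and $o\in\R^3$ is there a dynamo that is toroidal about $o$?
\end{prob}

We answer both parts completely. Planar dynamos exist for every $V$ and every $e_0$ (Corollary \ref{cor:planar}). Toroidal dynamos exist unless $V$ is a ball or a spherical shell with center $o$ (Corollary \ref{cor:tor}). In both cases the flow can be chosen smooth, with support in any given nonempty open subset of $V$.

The continuation step, which lets us prescribe where the flow lies, is suggested by the work of Baratchart and Gerhards \cite{bg} on the separation of core and crustal fields. There, toroidal magnetizations on a sphere are silent. For a localized magnetization nothing else can be silent, because a potential that vanishes where it is observed must vanish, by analytic continuation, throughout the connected source-free region. We apply this reasoning to the currents induced by a localized flow. They are silent, as far as the field component normal to the planes or spheres is concerned, except for the part of the field reflected by $\partial V$. We measure the resulting feedback by a determinant which is real analytic in the positions of the sources. If it vanished where the flow is allowed to be, it would vanish up to $\partial V$, where it can be computed. The sources are small rotors, as in the dynamo of Herzenberg \cite{herzenberg}. His rotors have skew axes and excite each other directly. Ours have parallel or concurrent axes, for which that mechanism is absent.

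Section \ref{sec:aux} fixes the functional setting and introduces the reflected field. In Section \ref{sec:rotor} we determine the response of a small, rapidly turning rotor. Section \ref{sec:main} contains the continuation argument and the solution of Problem \ref{prob:1}, and Section \ref{sec:conc} discusses its scope. The computation of the reflected field near the boundary is deferred to Appendix \ref{sec:app}.

\section{Auxiliary Notations and Results}\label{sec:aux}

Throughout, $V$ is as in Problem \ref{prob:1}, $n$ is its outer unit normal, and $\BB_r=\{|x|<r\}$. Magnetic fields are complex valued, the dot product is bilinear, and $\|\cdot\|$ is the norm of $L^2(\R^3)$. Integrals extend over $\R^3$ unless indicated otherwise. We set
\[
\X=\{B\in H^1(\R^3,\C^3):\ \dv B=0,\ \curl B=0\text{ in }\R^3\setminus\overline V\}.
\]
Note that $\|\nabla B\|=\|\curl B\|$ on $\X$. The usual weak form of \eqref{eqn:ind} is the following.

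\begin{defi}
Let $u\in C^\infty(\overline V,\R^3)$ be divergence-free and tangent to $\partial V$. A number $\lambda\in\C$ is an \emph{eigenvalue} of $u$ if there is $B\in\X\setminus\{0\}$ such that
\begin{align}\label{eqn:weak}
\lambda\int B\cdot C+\int_V\curl B\cdot\curl C=\int_V j\cdot\curl C\quad\text{for all }C\in\X,
\end{align}
with $j=u\times B$. We call $u$ a \emph{dynamo} if it has an eigenvalue with $\re\lambda>0$.
\end{defi}

Let $\re\lambda>0$. By the Lax--Milgram lemma, \eqref{eqn:weak} has a unique solution $B=R_\lambda j\in\X$ for each $j\in L^2(V,\C^3)$. It is holomorphic in $\lambda$ and satisfies
\begin{align}\label{eqn:energy}
\|\nabla B\|\le\|j\|,\qquad \re\lambda\,\|B\|^2\le\|j\|^2.
\end{align}
The divergence-free projection of a field in $C_c^\infty(V,\C^3)$ lies in $\X$. Taking it for $C$ shows that $(\lambda-\Delta)B=\curl j$ in $V$. The counterpart of $R_\lambda$ for a conductor filling $\R^3$ is
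\[
R^0_\lambda j=\curl(E_\lambda*j),\qquad E_\lambda(x)=\frac{e^{-\sqrt\lambda|x|}}{4\pi|x|}.
\]
It also obeys \eqref{eqn:energy}, and its matrix kernel is given by $G_\lambda(x,y)p=\nabla E_\lambda(x-y)\times p$. We call $(R_\lambda-R_\lambda^0)j$ the \emph{reflected field}.

\begin{lem}\label{lem:kernel}
The kernel $H_\lambda(x,y)$ of $R_\lambda-R^0_\lambda$ is real analytic on $V\times V$. Its columns are divergence-free in $x$ and its rows are divergence-free in $y$. It is holomorphic in $\lambda$ with values in $C^\infty(V\times V)$. At any fixed point of $V\times V$, each derivative of $H_\lambda$ is $O(e^{-c\sqrt\lambda})$ for some $c>0$ as $\lambda\to+\infty$ along the real axis.
\end{lem}

\begin{proof}
We have seen that $(\lambda-\Delta_x)H_\lambda=0$. For smooth $j$ and $\phi$ with compact support in $V$, both $R_\lambda$ and $R^0_\lambda$ map $(\lambda-\Delta)j$ to $\curl j$ and $\nabla\phi$ to $0$. Hence $(\lambda-\Delta_y)H_\lambda=0$ and the rows are divergence-free. The columns are so because both operators produce divergence-free fields. Analyticity follows from the elliptic equation $(2\lambda-\Delta_x-\Delta_y)H_\lambda=0$.

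Let $\psi\in C_c^\infty(\BB_r)$ be radial and nonnegative with integral one, and put $\psi_x=\psi(\cdot-x)$. If $x,y$ are at distance more than $r$ from $\partial V$, the mean value theorem for $\lambda-\Delta$ gives, for $p,q\in\C^3$,
\begin{align}\label{eqn:mean}
m(\lambda)^2\,p\cdot H_\lambda(x,y)q=\int\psi_x\,p\cdot(R_\lambda-R_\lambda^0)(\psi_yq),\qquad m(\lambda)=\int\psi(z)\frac{\sinh(\sqrt\lambda|z|)}{\sqrt\lambda|z|}\dd z.
\end{align}
Derivatives in $x$ and $y$ fall on $\psi$. Near a given $\lambda$ we have $m\neq0$ if $r$ is small, which proves holomorphy. For fixed $\psi$ and real $\lambda\to+\infty$, the function $m$ grows exponentially in $\sqrt\lambda$. The decay therefore follows from \eqref{eqn:energy}.
\end{proof}

We also need the toroidal-poloidal decomposition about the origin (see, e.g., \cite{bpc}). Put $\Lambda=x\times\nabla$. Then $x\cdot\curl F=\Lambda\cdot F$, and $\Lambda\cdot\Lambda$ is the angular Laplacian. On functions with zero mean over all spheres about the origin, let $\N=(-\Lambda\cdot\Lambda)^{-1}$. This operator divides the spherical harmonic component of degree $l$ by $l(l+1)$. It is therefore symmetric, bounded on $H^1(\R^3)$, and commutes with multiplication by radial functions.

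\begin{lem}\label{lem:mie}
\textnormal{(a)} If a vector valued distribution $F$ satisfies $\dv F=x\cdot F=x\cdot\curl F=0$, then $F=0$ in $\R^3\setminus\{0\}$.

\textnormal{(b)} Let $j\in H^2(\R^3,\C^3)$ have compact support in $\BB_r\setminus\{0\}$, let $F=\curl j$, and let $J\in C^2(\overline{\BB_r},\C^3)$ be divergence-free. Then
\begin{align}\label{eqn:mie}
\int j\cdot J=\int(x\cdot\curl F)\,\N(x\cdot J)+\int(x\cdot F)\,\N(x\cdot\curl J).
\end{align}
\end{lem}

\begin{proof}
The conditions in (a) are preserved by rotations and dilations. Mollifying over these, we may assume that $F$ is smooth off the origin. On each sphere it is then a tangential field with vanishing surface divergence and surface curl, hence zero.

For (b), set $T=\N(x\cdot\curl F)$ and $S=\N(x\cdot F)$. Part (a), applied to the difference of the two sides, gives $F=\curl(xT)+\curl\curl(xS)$. Writing $J=\curl C$ in $\BB_r$, we obtain
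\[
\int j\cdot J=\int F\cdot C=\int T\,x\cdot J+\int S\,x\cdot\curl J.\qedhere
\]
\end{proof}

\section{Currents Induced by Small Rotors}\label{sec:rotor}

Fix a real function $w\in C_c^\infty((\frac12,1))$ with $\int w(|x|)^2(x_1^2+x_2^2)\dd x=2$.

\begin{defi}\label{def:rotor}
The \emph{rotor} with center $x_0$, unit axis $e$, radius $a>0$ and strength $\kappa\in\R$ is the flow
\[
u(x)=\Omega(|x-x_0|)\,e\times(x-x_0),\qquad \Omega(r)=\kappa a^{-5}w(r/a)^2.
\]
For a vector field $B$ defined near $x_0$ we put $\beta(B)=e\cdot B(x_0)$ and $\beta'(B)=e\cdot\partial_eB(x_0)$.
\end{defi}

A rotor is smooth and divergence-free. It is orthogonal to $e$, and it is toroidal about every point of the line $x_0+\R e$. In this section $x_0=0$. We write $\partial_\varphi=(e\times x)\cdot\nabla$, and by the \emph{average} of a function or vector field we mean its average over all rotations about the axis. The parameter $\lambda$ ranges over a compact set $K\subset\{\re\lambda>0\}$. The first lemma is uniform in $\Omega$, which matters because $\Omega$ will be large.

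\begin{lem}\label{lem:scalar}
There is a constant $C$, depending only on $K$, such that every $f\in H^1(\R^3)$ with $(\lambda-\Delta+\Omega\partial_\varphi)f=g$ satisfies $\|f\|_{H^1}\le C\|g\|_{H^{-1}}$. If $f$ has average zero, then also
\[
\int|\Omega|\,|f|^2\le C\|g\|^2_{H^{-1}}.
\]
\end{lem}

\begin{proof}
Decompose $f=\sum_{m\in\mathbb Z}f_m$ with $\partial_\varphi f_m=imf_m$, and likewise $g$. These sums are orthogonal in $H^1$ and $H^{-1}$, and the first is orthogonal in $L^2(|\Omega|\dd x)$. We have
\[
\lambda\|f_m\|^2+\|\nabla f_m\|^2+im\int\Omega|f_m|^2=\langle g_m,\overline{f_m}\rangle .
\]
The real part gives $\|f_m\|_{H^1}\le C\|g_m\|_{H^{-1}}$. Since $\Omega$ does not change sign, the imaginary part then gives $|m|\int|\Omega||f_m|^2\le C\|g_m\|^2_{H^{-1}}$. It remains to sum over $m$.
\end{proof}

\begin{prop}\label{prop:rotor}
Let $0<2a<r_0\le1$, and let $B^{in},J\in C^2(\overline{\BB_{r_0}},\C^3)$ be divergence-free. There is a unique $b\in H^1(\R^3,\C^3)$ with
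\begin{align}\label{eqn:scat}
b=R_\lambda^0j,\qquad j=u\times(B^{in}+b).
\end{align}
The map $B^{in}\mapsto j\in L^2$ is bounded, linear, and holomorphic in $\lambda$. Moreover,
\begin{align}\label{eqn:point}
\Big|\int j\cdot J-\kappa\big(\beta'(B^{in})\beta(J)-\beta(B^{in})\beta'(J)\big)\Big|\le Ca^{1/2}\|B^{in}\|_{C^2}\|J\|_{C^2},
\end{align}
where $C$ depends only on $K$, $\kappa$ and $w$.
\end{prop}

\begin{proof}
We first derive scalar equations of the type used in \cite{bullard}. A solution $b$ of \eqref{eqn:scat} lies in $H^2$ and decays exponentially with its derivatives. Put $B=B^{in}+b$ and $F=\curl j=(\lambda-\Delta)b$, and define
\[
P=x\cdot B,\qquad Q=x\cdot\curl B,\qquad p=x\cdot b,\qquad q=x\cdot\curl b.
\]
Since $u$ and $B$ are divergence-free,
\begin{align}\label{eqn:F}
F=(B\cdot\nabla)u-(u\cdot\nabla)B=-\Omega\,\mathcal LB+|x|^{-1}\Omega'P\,e\times x,\qquad \mathcal LB=\partial_\varphi B-e\times B.
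\end{align}
The operator $\mathcal L$ generates rotations of vector fields. Thus it commutes with $\curl$, and $x\cdot\mathcal LB=\partial_\varphi P$. Using that $\nabla\Omega$ is radial, we find
\begin{align}
(\lambda-\Delta)p&=x\cdot F=-\Omega\partial_\varphi P,\label{eqn:p}\\
(\lambda-\Delta)q&=x\cdot\curl F=-\Omega\partial_\varphi Q+\Lambda\cdot\big(|x|^{-1}\Omega'P\,e\times x\big).\label{eqn:q}
\end{align}
If $B^{in}=0$, Lemma \ref{lem:scalar} gives first $p=0$ and then $q=0$, so $b=0$ by Lemma \ref{lem:mie}(a). The operator $b\mapsto R^0_\lambda(u\times b)$ is compact on $L^2(\BB_a,\C^3)$. Existence, uniqueness and holomorphy now follow from the Fredholm alternative.

To prove \eqref{eqn:point}, we normalize both $C^2$ norms to one. By linearity, we may treat the average of $B^{in}$ and the remainder separately.

Suppose that $B^{in}$ is axisymmetric. By the identity in \eqref{eqn:F}, the field $\curl(u\times B^{in})$ is axisymmetric and azimuthal. So is its convolution with $E_\lambda$, which is therefore parallel to $u$. This convolution solves \eqref{eqn:scat}, and hence $j=u\times B^{in}$. We may replace $J$ by its average, which changes neither $\int j\cdot J$ nor $\beta(J)$, $\beta'(J)$. In cylindrical coordinates $(\rho,\varphi,z)$ about the axis, an axisymmetric divergence-free $C^2$ field has axial component $\beta+O(|x|)$ and radial component $-\frac12\rho\beta'+O(|x|^2)$. Consequently,
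\[
j\cdot J=\Omega\rho\,(B^{in}_zJ_\rho-B^{in}_\rho J_z)=\tfrac12\Omega\rho^2\big(\beta'(B^{in})\beta(J)-\beta(B^{in})\beta'(J)\big)+O(|\Omega|a^3).
\]
Since $\int\Omega\rho^2=2\kappa$, integration yields \eqref{eqn:point} with an error $O(a)$.

Now suppose that $B^{in}$ has average zero. Then $\beta(B^{in})=\beta'(B^{in})=0$, and $b$ has average zero by uniqueness. Let $\chi\in C_c^\infty(\BB_{2a})$ be radial, with $\chi=1$ on $\BB_a$ and $|\nabla\chi|\le C/a$. For any $C^1$ field $Z$ we have
\begin{align}\label{eqn:cut}
\|\chi\,x\cdot Z\|_{H^1}\le Ca^{3/2}\|Z\|_{C^1}.
\end{align}
The function $f=p+\chi\,x\cdot B^{in}$ equals $P$ on $\BB_a$, and \eqref{eqn:p} shows that
\[
(\lambda-\Delta+\Omega\partial_\varphi)f=(\lambda-\Delta)(\chi\,x\cdot B^{in}).
\]
Lemma \ref{lem:scalar} and \eqref{eqn:cut} give $\|p\|_{H^1}\le Ca^{3/2}$ and $\int|\Omega||P|^2\le Ca^3$. From the form of $\Omega$ we have $|\Omega'|^2\le Ca^{-7}|\Omega|$, so $\|\Omega'P\|\le Ca^{-2}$. The last term in \eqref{eqn:q} therefore has $H^{-1}$ norm at most $Ca\|\Omega'P\|\le Ca^{-1}$. Applying Lemma \ref{lem:scalar} in the same way to $q+\chi\,x\cdot\curl B^{in}$, we obtain $\|q\|_{H^1}\le Ca^{-1}$. Finally, $\chi=1$ on the support of $F$, so \eqref{eqn:mie} reads
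\[
\int j\cdot J=\int\big((\lambda-\Delta)q\big)\,\N(\chi\,x\cdot J)+\int\big((\lambda-\Delta)p\big)\,\N(\chi\,x\cdot\curl J).
\]
By \eqref{eqn:cut}, the modulus of the right hand side is at most $C(a^{-1}+a^{3/2})a^{3/2}\le Ca^{1/2}$.
\end{proof}

\begin{rem}
That a fast rotor responds mainly to the axisymmetric part of the ambient field goes back to the explicit solutions for rigid spheres in \cite{hl,herzenberg}. Proposition \ref{prop:rotor} is a version for smooth profiles, with an error bound in operator norm.
\end{rem}

\section{Existence of Dynamos}\label{sec:main}

We treat the two parts of Problem \ref{prob:1} together. Let the \emph{axis field} $e$ be either
\[
e(x)=e_0\quad\text{(planar case)}\qquad\text{or}\qquad e(x)=\frac{x-o}{|x-o|}\quad\text{(toroidal case)}.
\]
We put $V'=V$ in the first case and $V'=V\setminus\{o\}$ in the second. A rotor with center $x_0\in V'$ and axis $e(x_0)$ is everywhere orthogonal to the axis field. Sections \ref{sec:coupling} and \ref{sec:growth} rest on the assumption that
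\begin{align}\label{eqn:oblique}
e(z)\times n(z)\neq0\quad\text{at some point }z\in\partial V\text{ where }e\text{ is defined}.
\end{align}
The remaining case is the subject of Section \ref{sec:sphere}.

\subsection{Coupling through the Boundary}\label{sec:coupling}

The vectors $e(x)$, $e(y)$ and $x-y$ are always coplanar, whence
\begin{align}\label{eqn:silent}
e(x)\cdot G_\lambda(x,y)e(y)=0,\qquad x\neq y.
\end{align}
In an unbounded conductor, an axial current at one rotor thus produces no axial field at another. Any such feedback has to come from the reflected field.

\begin{defi}\label{def:M}
For $x_1,x_2\in V'$ put $e_k=e(x_k)$. The \emph{coupling matrix} $\M_\lambda(x_1,x_2)$ is the $4\times4$ matrix whose entry in row $(k,i)$ and column $(l,i')$ is
\[
(e_k\cdot\nabla_x)^i(e_l\cdot\nabla_y)^{i'}\big[e_k\cdot H_\lambda(x,y)e_l\big]\Big|_{x=x_k,\,y=x_l},\qquad k,l\in\{1,2\},\quad i,i'\in\{0,1\}.
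\]
\end{defi}

\begin{thm}\label{thm:coupling}
Assume \eqref{eqn:oblique}. Then every nonempty open set $U\subset V'$ contains distinct points $x_1,x_2$ with $\det\M_1(x_1,x_2)\neq0$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:kernel}, the function $\det\M_1$ is real analytic on the connected set $V'\times V'$. If the assertion failed, it would vanish on $U\times U$ and hence identically. It is therefore enough to find one pair of points, anywhere in $V'$, at which it is nonzero. We look for them near $z$.

Choose right-handed orthonormal coordinates with $z=0$, $n(z)=(0,0,1)$ and $e:=e(z)=(s,0,c)$, where $s>0$. An asterisk denotes reflection of the third coordinate. Let $L(X)=\log(|X|+X_3)$. Lemma \ref{lem:half} shows that, as $\varepsilon\to0$,
\[
\varepsilon^2\,e\cdot H_1(\varepsilon x,\varepsilon y)e\ \longrightarrow\ -\frac{s}{4\pi}(\partial_2\partial_eL)(x^*-y)
\]
at all points $x,y$ of the lower half-space, and that all derivatives of the rescaled kernel converge as well. Take $\xi_1=(0,0,-\frac12)$ and $\xi_2=(0,t,-\frac12)$, and note that $e(\varepsilon\xi_k)\to e$. After multiplication of its rows and columns by powers of $\varepsilon$, the matrix $\M_1(\varepsilon\xi_1,\varepsilon\xi_2)$ converges to the matrix with the $2\times2$ blocks
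\[
-\frac{s}{4\pi}\,A(\xi_k^*-\xi_l),\qquad
A=\begin{pmatrix}\partial_e&-\partial_e^2\\ \partial_{e^*}\partial_e&-\partial_{e^*}\partial_e^2\end{pmatrix}\partial_2L .
\]
The function $A$ is odd in $X_2$. So the diagonal blocks vanish, and the other two involve $A(0,\mp t,1)=\mp t\,\partial_2A(0,0,1)+O(t^3)$. On the plane $X_2=0$ we have
\[
\partial_2^2L=\frac1{|X|(|X|+X_3)}=\frac1{2X_3^2}-\frac{3X_1^2}{8X_3^4}+O(X_1^4).
\]
Differentiating along $e=(s,0,c)$ and $e^*=(s,0,-c)$ gives
\[
\partial_2A(0,0,1)=\begin{pmatrix}-c&-3c^2+\frac34s^2\\[2pt] -3c^2-\frac34s^2&-12c^3-3s^2c\end{pmatrix},
\]
whose determinant is $3c^2+\frac9{16}s^4$. The limit matrix thus has determinant
\[
\Big(\frac{st}{4\pi}\Big)^4\Big(3c^2+\frac9{16}s^4\Big)^2+O(t^6).
\]
This is nonzero for small $t>0$. Fixing such a $t$ and taking $\varepsilon$ small finishes the proof.
\end{proof}

\subsection{Growing Modes}\label{sec:growth}

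Theorem \ref{thm:coupling} gives no control on the phase of the feedback. None is needed, because the coupling decays rapidly in $\lambda$. The next lemma expresses the principle, familiar from control theory \cite{nyquist}, that a feedback loop with a delay is unstable for some value of the gain.

\begin{lem}\label{lem:nyq}
Let $M(\lambda)$ be a holomorphic $4\times4$ matrix function on $\{\re\lambda>\gamma\}$. Suppose that $\det M\not\equiv0$ and that $M(\lambda)=O(e^{-c\sqrt\lambda})$ for some $c>0$ as $\lambda\to+\infty$ along the real axis. Then there are $\kappa\in\R\setminus\{0\}$ and $\lambda_*$ with $\re\lambda_*>\gamma$ such that $\det(I-\kappa M(\lambda_*))=0$.
\end{lem}

\begin{proof}
Suppose that $M(\lambda)$ never has a nonzero real eigenvalue. Then $\det M$ has no zero. Otherwise, by Hurwitz's theorem, $\det(M-\mu I)$ would have a zero for all small real $\mu\neq0$. So the eigenvalues $\mu_1,\dots,\mu_4$ of $M(\lambda)$ are never real. The sum $\ell$ of their principal logarithms is continuous with $e^\ell=\det M$, hence holomorphic, and $|\im\ell|<4\pi$. Therefore $h=\re e^{\ell/8}$ is a positive harmonic function on the half-plane. Harnack's inequality gives $h(\lambda)\ge c'/\lambda$ for large real $\lambda$, with $c'>0$. Since $|\det M|\ge h^8$, this contradicts the decay of $M$.
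\end{proof}

\begin{thm}\label{thm:main}
Assume \eqref{eqn:oblique}, let $U\subset V$ be open and nonempty, and let $\gamma>0$. Then there is a divergence-free flow $u\in C_c^\infty(U,\R^3)$ with $e\cdot u=0$ that has an eigenvalue $\lambda$ with $\re\lambda>\gamma$.
\end{thm}

\begin{proof}
Take $x_1,x_2\in U\cap V'$ as in Theorem \ref{thm:coupling}. Let $D_1,D_2\subset U\cap V'$ be disjoint closed balls of radius $r_0\le1$ about these points. Put
\[
M(\lambda)=\M_\lambda(x_1,x_2)\,\J,\qquad \J=\operatorname{diag}\left(\begin{pmatrix}0&1\\-1&0\end{pmatrix},\begin{pmatrix}0&1\\-1&0\end{pmatrix}\right).
\]
As $\det M(1)\neq0$, Lemmas \ref{lem:kernel} and \ref{lem:nyq} provide $\kappa$ and $\lambda_*$. The function $\det(I-\kappa M(\lambda))$ vanishes at $\lambda_*$, but not identically, since it tends to $1$ along the real axis. Fix a closed disk $K\subset\{\re\lambda>\gamma\}$ with center $\lambda_*$. For $2a<r_0$, let $u_k$ be the rotor with center $x_k$, axis $e_k$, radius $a$ and strength $\kappa$. We claim that $u=u_1+u_2$ has an eigenvalue in $K$ when $a$ is small.

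Let $\Y$ be the Banach space of pairs $Y=(B_1,B_2)$ of divergence-free fields $B_k\in C^2(D_k,\C^3)$. Let $b_k$ and $j_k$ be the solution of \eqref{eqn:scat} for the rotor $u_k$ and $B^{in}=B_k$. Define an operator $\T_a(\lambda)$ on $\Y$ by
\[
(\T_aY)_k(x)=\sum_{l=1}^2\int G_{kl}(x,y)j_l(y)\dd y,\quad x\in D_k,\qquad
G_{kl}=\begin{cases}H_\lambda,&k=l,\\ H_\lambda+G_\lambda,&k\neq l.\end{cases}
\]
In other words, $(\T_aY)_k$ is the restriction of $R_\lambda(j_1+j_2)-b_k$ to $D_k$. Suppose that $\T_aY=Y\neq0$ and put $B=R_\lambda(j_1+j_2)$. Then $B=B_k+b_k$ on $D_k$, so $u\times B=j_1+j_2$. Also $B\neq0$, since otherwise $j_1=j_2=0$ and $Y=\T_aY=0$. Hence $\lambda$ is an eigenvalue of $u$, and it remains to find $\lambda\in K$ for which $I-\T_a(\lambda)$ is not injective.

For $x\in D_k$, $\lambda\in K$ and $|\alpha|\le2$, the rows of $\partial_x^\alpha G_{kl}(x,\cdot)$ form a bounded family of divergence-free fields in $C^2(D_l)$. Using them as $J$ in \eqref{eqn:point}, we get
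\[
\T_a=\kappa\,\mathcal U\J\mathcal B+\mathcal E_a,\qquad \sup_{\lambda\in K}\|\mathcal E_a(\lambda)\|_{\Y\to\Y}\le Ca^{1/2}.
\]
Here $\mathcal BY=(\beta_1(B_1),\beta_1'(B_1),\beta_2(B_2),\beta_2'(B_2))$ collects the functionals of Definition \ref{def:rotor} for the two rotors, and $\mathcal U(\lambda):\C^4\to\Y$ is given by
\[
\big(\mathcal U(c_1,c_1',c_2,c_2')\big)_k(x)=\sum_{l=1}^2(c_l+c_l'\,e_l\cdot\nabla_y)\,G_{kl}(x,y)e_l\Big|_{y=x_l}.
\]
All these operators are holomorphic in $\lambda$. The axis field is constant on the segment through $x_k$ in the direction $e_k$. So \eqref{eqn:silent} may be differentiated along the two axes, and $G_\lambda$ does not contribute to $\mathcal B\,\mathcal U$. Thus $\mathcal B\,\mathcal U=\M_\lambda(x_1,x_2)$.

For small $a$, the operator $I-\mathcal E_a$ is invertible. Then $I-\T_a$ fails to be injective exactly at the zeros of
\[
d_a(\lambda)=\det\big(I-\kappa\,\mathcal B(I-\mathcal E_a)^{-1}\mathcal U\J\big).
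\]
As $a\to0$, these holomorphic functions converge uniformly on $K$ to $\det(I-\kappa M(\lambda))$. By Hurwitz's theorem, $d_a$ has a zero in $K$ for all small $a$.
\end{proof}

\begin{cor}\label{cor:planar}
For every $V$, every unit vector $e_0$ and every nonempty open $U\subset V$, there is a dynamo $u\in C_c^\infty(U,\R^3)$ with $e_0\cdot u=0$.
\end{cor}

\begin{proof}
Condition \eqref{eqn:oblique} holds at a point of $\overline V$ which maximizes a nonzero linear form that vanishes at $e_0$.
\end{proof}

Taking a ball for $V$, Corollary \ref{cor:planar} disproves the planar velocity conjecture discussed in \cite{bij}.

\subsection{The Case of a Concentric Conductor}\label{sec:sphere}

In the toroidal case, \eqref{eqn:oblique} fails exactly when $|x-o|$ is locally constant on $\partial V$. This means that $V$ is a ball or a spherical shell with center $o$. The classical theorem then applies \cite{bullard,backus,ij}. We recall its proof in the present setting.

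\begin{prop}\label{prop:classic}
If $V$ is a ball or a spherical shell with center $o$, then no flow that is toroidal about $o$ is a dynamo.
\end{prop}

\begin{proof}
Let $o=0$, and let $B\in\X$ solve \eqref{eqn:weak} with $j=u\times B$ and $\re\lambda>0$. Since $x\cdot u=0$, the function $P=x\cdot B$ satisfies $\Delta P=\lambda P+u\cdot\nabla P$ in $V$. It is harmonic outside $\overline V$ and decays at infinity. In $\R^3$ we have $\Delta P=-\Lambda\cdot\curl B$, and each spherical harmonic component of this distribution is locally square integrable. As $\partial V$ consists of spheres about $0$, no part of $\Delta P$ is carried by $\partial V$. Multiplying by $\overline P$ and integrating gives
\[
\re\lambda\int_V|P|^2+\|\nabla P\|^2=0,
\]
so $P=0$. By Lemma \ref{lem:mie}(a), $B=\curl(xT)$ with $T=\N(x\cdot\curl B)=\N(\Lambda\cdot B)$. This function lies in $H^1$ and vanishes outside $V$. Since $u\times B=-x\,(u\cdot\nabla T)$, equation \eqref{eqn:ind} says that $(\lambda-\Delta+u\cdot\nabla)T$ is radial in $V$. But $T$ has zero spherical means. Multiplying by $\overline T$ and integrating therefore yields $T=0$.
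\end{proof}

\begin{cor}\label{cor:tor}
For $o\in\R^3$, the following statements are equivalent.
\begin{itemize}
\item[\textnormal{(a)}] $V$ is neither a ball nor a spherical shell with center $o$.
\item[\textnormal{(b)}] There is a dynamo in $V$ that is toroidal about $o$.
\item[\textnormal{(c)}] Every nonempty open subset of $V$ contains the support of a smooth dynamo that is toroidal about $o$.
\end{itemize}
\end{cor}

\begin{proof}
Theorem \ref{thm:main} shows that (a) implies (c), which clearly implies (b). Proposition \ref{prop:classic} shows that (b) implies (a).
\end{proof}

\begin{rem}
Condition (a) holds for every spheroid that is not a ball. It also holds for a ball with an arbitrarily small bump on its boundary, even if the flow is confined to a region far from the bump. The dynamos of Theorem \ref{thm:main} satisfy $u\cdot\curl u=0$ everywhere, since each rotor is axisymmetric and azimuthal.
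\end{rem}

\section{Conclusion}\label{sec:conc}

We have shown that the planar velocity theorem holds in no bounded conductor, and that the toroidal velocity theorem holds precisely in concentric balls and shells. In all other cases the field reflected by the boundary closes a feedback loop, and analytic continuation makes this loop available in every open part of the conductor. The result is qualitative. The magnetic Reynolds number of the rotors is of order $a^{-3}$, we give no numerical bound on how small $a$ must be, and the growing mode may be oscillatory. In particular, we do not claim that the mechanism is efficient for the flattening and the flow speeds of the Earth's core. Two questions are left open: (1) how fast the least Reynolds number of a toroidal dynamo grows as $V$ approaches a ball, and (2) whether the same conclusions hold for flows tangent to other families of surfaces, such as the equipotential surfaces of a rotating body.

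\appendix
\section{Appendix: The Reflected Field near the Boundary}\label{sec:app}

We use the coordinates and notation of the proof of Theorem \ref{thm:coupling}, and we write $\nu=(0,0,1)$ and $\R^3_-=\{x_3<0\}$. The field of a current dipole in a conducting half-space is classical (cf.\ \cite{hl}). We derive it in the form needed above.

\begin{lem}\label{lem:half}
For $x,y\in\R^3_-$ and $p\in\C^3$,
\begin{align}\label{eqn:half}
\lim_{\varepsilon\to0}\varepsilon^2H_1(\varepsilon x,\varepsilon y)p=-\frac1{4\pi}\nabla_x\big[(\partial_pL)(x^*-y)\big]\times\nu ,
\end{align}
and all derivatives in $x$ and $y$ converge as well.
\end{lem}

\begin{proof}
By scaling, $\varepsilon^2H_1(\varepsilon x,\varepsilon y)$ is the kernel of the reflected field for the conductor $V/\varepsilon$ and $\lambda=\varepsilon^2$. Fix $j\in C_c^\infty(\R^3_-,\C^3)$, and let $B_\varepsilon$ solve \eqref{eqn:weak} for this conductor and this $\lambda$. By \eqref{eqn:energy}, $\|\nabla B_\varepsilon\|$ and $\varepsilon\|B_\varepsilon\|$ are bounded, and so is the $L^6$ norm of $B_\varepsilon$. Every weak limit $B$ in $L^6$ therefore satisfies $\nabla B\in L^2$ and
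\begin{align}\label{eqn:lim}
\dv B=0\ \text{ in }\R^3,\qquad \curl B=0\ \text{ for }x_3>0,\qquad \curl(\curl B-j)=0\ \text{ for }x_3<0 .
\end{align}
These conditions determine $B$. Indeed, if $j=0$, then $\curl B=\nabla v$ in $\R^3_-$ for some $v$. Extending $v$ evenly, we get $\|\curl B\|^2=\int\curl B\cdot\nabla\overline v=0$, and so $B=0$.

We now write down the solution. Put $v_0=\dv(E_0*j)$, so that $\curl\curl(E_0*j)=j+\nabla v_0$. On $\{x_3\ge0\}$ define the harmonic function
\[
W(x)=\frac1{4\pi}\int j(y)\cdot(\nabla L)(x-y)\dd y .
\]
Since $\partial_3L=1/|X|$, we have $\partial_3W=v_0$. Set $T(x)=-W(x_1,x_2,|x_3|)$ and $h=\nabla T\times\nu$. The field $h$ is continuous across $\{x_3=0\}$ and divergence-free, with $h\in L^6$ and $\nabla h\in L^2$. In each half-space $\curl h=\nabla\partial_3T$, which equals $-\nabla v_0$ for $x_3>0$ and is a gradient for $x_3<0$. Hence $B=\curl(E_0*j)+h$ solves \eqref{eqn:lim}.

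It follows that the reflected fields $B_\varepsilon-R^0_{\varepsilon^2}j$ converge to $h$ in the sense of distributions. In $\R^3_-$, the map $j\mapsto h$ has the right hand side of \eqref{eqn:half} as its kernel, and this kernel is harmonic in each variable. We finally apply \eqref{eqn:mean}, together with its derivatives, and use that $m(\varepsilon^2)\to1$. This turns the weak convergence into pointwise convergence of the kernels and of all their derivatives.
\end{proof}

\end{document}
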